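# Exact capacity results for the Gaussian interference channel with weak interference

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the sum capacity of the symmetric two-user Gaussian interference channel, with power $P$ and cross power gain $a$, whenever $a\le 1/100$ and $a^2P\ge40$. For large $P$ this covers every interference exponent $\log\mathrm{INR}/\log\mathrm{SNR}$ strictly between $1/2$ and $1$. For a class of asymmetric channels we show that the capacity region equals the Gaussian Han–Kobayashi region on an explicit half-plane. For the Z-interference channel with $0<a<1$, we determine the entire capacity region when $P_2\ge 8(1+aP_1)$, and for all powers the part with $R_2>\log_2 3$ bits.

The converse combines an estimation bound, resembling the "modified host" argument of Grover, Wagner and Sahai, with a dimension-free improvement of the logarithmic Sobolev inequality.

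## 1. The problem and the results

Logarithms are natural, and $\{i,j\}=\{1,2\}$. The channel is
$$Y_i=X_i+\sqrt{a_j}\,X_j+Z_i ,$$
where $Z_1,Z_2$ are independent $N(0,I_n)$ vectors. The codewords $X_1,X_2\in\mathbb R^n$ carry independent messages and satisfy $E|X_i|^2\le nP_i$, with $P_i>0$. Receiver $i$ must decode message $i$ with vanishing error probability. The codes are otherwise arbitrary.

For $q_i\in[0,P_i]$, put $N_i=1+a_iq_i$ and
$$\alpha_i=\tfrac12\log(1+P_i+a_jP_j),\qquad \beta_i=\tfrac12\log\Big(1+\frac{P_i}{N_j}\Big),$$
$$\gamma_i=\tfrac12\log\frac{1+q_i+a_jP_j}{N_i},\qquad \delta_i=\tfrac12\log\frac{N_j+q_i}{N_1N_2}.$$
Let $\mathcal H(q_1,q_2)$ be the set of nonnegative rate pairs satisfying, for $i=1,2$,
$$R_i\le\beta_i,\quad R_1+R_2\le\alpha_j+\delta_i,\quad R_1+R_2\le\gamma_1+\gamma_2,\quad 2R_i+R_j\le\alpha_i+\delta_i+\gamma_j.\tag{1}$$
All these pairs are achievable. Indeed, (1) is the Han–Kobayashi region [2], in the compact form of [3], for Gaussian inputs with private powers $q_i$ and no time sharing.

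### Previous results

- The capacity region is known under strong interference, $a_1,a_2\ge1$ [2, 4].
- The sum capacity is known for one-sided and mixed interference. It is also known for noisy interference, which in the symmetric case means $\sqrt a(1+aP)\le\frac12$ [4, 5].
- For general weak interference, Etkin, Tse and Wang [6] found the capacity region to within half a bit per real dimension. Etkin and Nam [7] sharpened the sum-rate bounds without closing the gap. Nam singles out $a\approx P^{-1/3}$ as a regime where the gap is especially large.
- For the Z-channel ($a_2=0$, $0<a_1<1$), the two corner points are known, by work of Sato [4], Costa [8] and Polyanskiy–Wu [9]. Gohari, Nair and Ng [10] give further bounds. Liu [11] records both the region and the slope at Costa's corner as open.

### New results

**Theorem 1.** Suppose $a_1(1+a_2P_2)\ge15$ and $a_2(1+a_1P_1)\ge15$. A rate pair with
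$$R_1+R_2>\max(\alpha_1,\alpha_2)+\tfrac12\log19$$
is achievable if and only if it lies in some $\mathcal H(q_1,q_2)$.

**Theorem 2 (sum capacity).** Let $a_1=a_2=a\le1/100$ and $P_1=P_2=P\ge40/a^2$. Then
$$C_{\rm sum}=\begin{cases}\displaystyle\log\frac{a(1+P+aP)}{1-a+a^2+a^3P}, & a^3(1+a)P\le1-a^3,\\[3mm] \displaystyle\frac12\log\frac{(1+a)^2(1+P+aP)}{4a}, & \text{otherwise.}\end{cases}$$

This includes $a=P^{-1/3}$ for all $P\ge10^6$. The rate was known to be achievable [12], and the converse is new.

**Theorem 3 (Z-channel).** Let $a_2=0$ and $a_1=a\in(0,1)$. Let $\mathcal Z$ be the union over $q\in[0,P_1]$ of the sets of nonnegative pairs with
$$R_1\le\tfrac12\log(1+P_1),\qquad R_2\le\tfrac12\log\Big(1+\frac{P_2}{1+aq}\Big),$$
$$R_1+R_2\le\tfrac12\log\frac{(1+q)(1+aP_1+P_2)}{1+aq}.$$

1. If $P_2\ge8(1+aP_1)$, the capacity region is exactly $\mathcal Z$.
2. For all powers, a pair with $R_2>\log3$ is achievable if and only if it lies in $\mathcal Z$.
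3. If $P_2>8$, the slope of the boundary at Costa's corner, where $R_2=\frac12\log(1+P_2)$, is
$$\frac{dR_1}{dR_2}=-1-\frac{(1-a)(1+P_2)}{aP_2}.$$

These theorems do not determine the capacity region for all parameters, and the constants are not claimed to be optimal. Some restriction is necessary, because in other regimes power control beats the fixed-power scheme [8].

### The method

Grover, Wagner and Sahai [1] study a host signal that is changed by a power-limited input and then observed in Gaussian noise. Their converse uses the estimate of the *modified* host as an estimate of the *original* host. Maximum entropy turns the estimation error into an information bound, and Cauchy–Schwarz controls the cross term between the error and the modification. They note that this last step is loose, since the two cannot in general be aligned.

One step of our argument has a similar form, with "codeword plus interference" as the host. The modification is a transport that turns the interference into Gaussian noise. We pay for the cross term with the slack in the maximum-entropy step (Lemma 3). Lemmas 1 and 2 supply the power constraint on the modification.

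As in [1], the resulting bounds are expressed through an estimation error. For an arbitrary code, this error defines the "private power" $q_i$. Estimation errors and transport inequalities were used earlier for interference channels in [13] and [9], respectively.

## 2. Preliminaries

For a random vector $W\in\mathbb R^n$ with smooth positive density $p$, write
$$\rho_W=-\nabla\log p(W),\qquad J(W)=\tfrac1nE|\rho_W|^2.$$
If $E|W|^2$ and $J(W)$ are finite, integration by parts gives $E\rho_W=0$ and $E\langle\rho_W,W\rangle=n$.

Call $W$ *smoothed* if $W=A+Z$, where $A$ is square integrable and $Z\sim N(0,\sigma^2I)$ is independent of $A$, with $\sigma>0$. Then $E[Z|W]=\sigma^2\rho_W$, and so
$$E|A-E[A|W]|^2=n\big(\sigma^2-\sigma^4J(W)\big),\qquad \frac n{E|W|^2}\le J(W)\le\frac1{\sigma^2}.\tag{2}$$

Relative entropy and relative Fisher information with respect to $N(0,I)$ are
$$D(U)=\tfrac n2\log2\pi+\tfrac12E|U|^2-h(U),$$
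$$K(U)=E|U-\rho_U|^2=E|U|^2-2n+nJ(U).$$

A vector $U$, or its law, is *$r$-subgaussian* if $Ee^{\langle\lambda,U\rangle}\le e^{r|\lambda|^2/2}$ for all $\lambda\in\mathbb R^n$. This implies $EU=0$ and $E|U|^2\le rn$. If the law $Q$ is $r$-subgaussian, the Donsker–Varadhan inequality with linear test functions gives
$$D(Q'\|Q)\ge\frac{|\operatorname{mean}(Q')|^2}{2r}.\tag{3}$$
We use maximum entropy in the form
$$h(V)\le\frac n2\log(2\pi s)+\frac{E|V|^2}{2s}\qquad(s>0).\tag{4}$$

## 3. An improved logarithmic Sobolev inequality

The Gaussian logarithmic Sobolev inequality says $D\le K/2$. Fathi, Indrei and Ledoux [14] improved the constant for measures satisfying a Poincaré inequality. We need an improvement that assumes only subgaussianity.

**Lemma 1.** If $U$ is $5$-subgaussian, with smooth positive density and $J(U)<\infty$, then $D(U)\le\frac5{12}K(U)$.

*Proof.* Write $K=K(U)$, and let $G\sim N(0,I)$ be independent of $U$. For $\theta\in(0,1)$ put
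$$Y=\sqrt\theta\,U+\sqrt{1-\theta}\,G,\qquad Y'=\sqrt{1-\theta}\,U-\sqrt\theta\,G,$$
and let $d(\theta)=D(Y)$ and $k(\theta)=K(Y)/\theta$. De Bruijn's identity and the decay of Fisher information along the Ornstein–Uhlenbeck semigroup [15] state that
$$d(\theta)=\frac12\int_0^\theta k\quad(0\le\theta\le1),\qquad 0\le k\le K.$$
Let $M(\theta)=\int_0^\theta(K-k)$. This function is nondecreasing and $M(1)=K-2D(U)$. It therefore suffices to show $M(1/2)\ge K/6$.

The pair $(Y,Y')$ is an orthogonal transform of $(U,G)$. Hence
$$I(Y;Y')=d(1)-d(1-\theta)-d(\theta)\le\tfrac12\theta K-d(\theta)=\tfrac12M(\theta).$$

Next, $G=\sqrt{1-\theta}\,Y-\sqrt\theta\,Y'$ and $E[G|Y]=\sqrt{1-\theta}\,\rho_Y$. Therefore
$$E[Y'|Y]=\sqrt{\tfrac{1-\theta}{\theta}}\,(Y-\rho_Y).$$
The vector $Y'$ is $(5-4\theta)$-subgaussian. Applying (3) to its conditional law given $Y$ yields
$$I(Y;Y')\ge\frac{(1-\theta)k(\theta)}{2(5-4\theta)}.$$

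The two bounds together give
$$M'=K-k\ge K-\Big(4+\frac1{1-\theta}\Big)M.$$
Multiply by $e^{4\theta}/(1-\theta)$ and integrate over $[0,1/2]$:
$$2e^2M(1/2)\ge K\int_0^{1/2}\frac{e^{4\theta}}{1-\theta}\,d\theta=Ke^4\big(E_1(2)-E_1(4)\big).$$
Here $E_1(x)=\int_x^\infty e^{-y}\,dy/y$ is the exponential integral, with $E_1(2)=0.0489005\ldots$ and $E_1(4)=0.0037793\ldots$. Thus $e^2(E_1(2)-E_1(4))=0.33340\ldots>1/3$, and $M(1/2)\ge K/6$. ∎

## 4. Reduction to the subgaussian case

Interference from a codebook need not be subgaussian with a useful constant. We make it so by conditioning on an auxiliary variable $T$, at a small cost in Fisher information. The variable $T$ is the classical optimal test channel of rate–distortion theory, or equivalently the maximum-likelihood mixing variable [16]. Gaussian mixtures also appear in the stability theory of the logarithmic Sobolev inequality [17].

**Lemma 2.** Let $W$ be smoothed. There is a square-integrable vector $T$, generated from $W$ by a Markov kernel, such that $U=W-T$ satisfies $E[U|T]=0$ and the following holds. Put
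$$B=E|U|^2-2n+nJ(W),\qquad \bar D=\tfrac n2\log2\pi+\tfrac12E|U|^2-h(U|T).$$
Then
$$0\le\bar D\le\tfrac49B,\qquad 0\le E\langle T,\rho_W\rangle\le\tfrac13B.\tag{5}$$

*Proof.* **Construction.** Let $p$ be the density of $W$. Put
$$\phi_t(w)=e^{-|w-t|^2/10},\qquad g_\nu(w)=\int\phi_t(w)\,\nu(dt).$$
Maximize $E\log g_\nu(W)$ over subprobability measures $\nu$. This set is vaguely compact, $g_\nu(w)$ is vaguely continuous in $\nu$, and $\log g_\nu\le0$. By Fatou's lemma a maximizer $\nu$ exists. Its value is finite, by comparison with the point mass at $0$. It has mass one, since otherwise normalizing would increase the value. Write $g=g_\nu$.

Mix $\nu$ with a point mass at $t$ of weight $\eta$. Optimality gives
$$\eta^{-1}E\log\Big(1+\eta\Big(\frac{\phi_t(W)}{g(W)}-1\Big)\Big)\le0 .$$
Letting $\eta\downarrow0$, monotone convergence yields
$$L(t):=E\frac{\phi_t(W)}{g(W)}\le1\quad\text{for every }t.$$
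Since $\int L\,d\nu=1$, we have $L=1$ $\nu$-almost everywhere.

Given $W=w$, draw $T$ from $\phi_t(w)\nu(dt)/g(w)$. Then $T\sim\nu$, and the density of $W$ given $T=t$ is $p\phi_t/g$. Completing the square,
$$E\big[e^{\langle\lambda,U\rangle}\,\big|\,T=t\big]=e^{5|\lambda|^2/2}L(t+5\lambda)\le e^{5|\lambda|^2/2}.$$
So $U$ is conditionally $5$-subgaussian. In particular $E[U|T]=0$, and $T$ is square integrable.

**The cost in Fisher information.** Let $\hat T=E[T|W]$ and $m=E|T-\hat T|^2$. Since $\nabla\log g(W)=(\hat T-W)/5$, the negative score of the conditional density is
$$\tilde\rho=\rho_W-\tfrac15(T-\hat T).$$
The vector $T-\hat T$ is orthogonal to all square-integrable functions of $W$, so $E|\tilde\rho|^2=nJ(W)+m/25$. The average conditional relative Fisher information is therefore
$$\bar K:=E|U-\tilde\rho|^2=B+m/25 .$$
On the other hand,
$$U-\tilde\rho=(W-\hat T-\rho_W)-\tfrac45(T-\hat T),$$
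so the same orthogonality gives $\bar K\ge16m/25$. It follows that $m\le\frac53B$ and $\bar K\le\frac{16}{15}B$.

Lemma 1, applied conditionally on $T$, gives $0\le\bar D\le\frac5{12}\bar K\le\frac49B$. Finally, $E[\tilde\rho|T]=0$ gives $E\langle T,\rho_W\rangle=m/5\le B/3$. ∎

## 5. The modified-host inequality

The next lemma is the step that resembles the converse of [1]. For standard Gaussian $U$ it reduces to the tangent-line form of Costa's concavity of entropy power [8].

**Lemma 3.** Let $X,U$ be independent and square integrable, with $EU=0$ and $D(U)<\infty$. Let $O$ be $X$ plus independent $N(0,bI)$ noise, where $b>2$. Define $q\ge0$ by $J(O)=1/(q+b)$. Then
$$h(X+U)-h(O)\le\frac n2\log\frac{1+q}{b+q}+\frac{E|U|^2-n}{2(1+q)}+\Big(\frac1{1+q}+\frac2{b-2}\Big)D(U).$$

*Proof.* Set
$$u=b-1,\qquad s=1+q,\qquad \kappa=J(O)=\frac1{s+u},\qquad v=u(1-u\kappa)=\frac{us}{s+u}.$$

**Step 1: modify the host.** Talagrand's inequality [18] gives a coupling of $U$ with $G\sim N(0,I)$ such that $\tau=U-G$ has power
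$$\Pi:=E|\tau|^2\le2D(U).$$
Take $X$, $(U,G)$ and $Z\sim N(0,uI)$ independent. The host is $H=X+U$, and the modified host is $H-\tau=X+G$. We realize $O$ as its noisy observation, $O=X+G+Z$.

The conditional mean of the modified host is $O-u\rho_O$. As an estimate of $H$, it has error
$$\varepsilon=H-O+u\rho_O=\tau-Z+u\rho_O .$$
Let $\Delta$ be the average relative entropy of the law of $\varepsilon$ given $O$, with respect to $N(0,vI)$. Since $h(O|H)\ge h(Z)$,
$$h(H)-h(O)\le h(H|O)-h(Z)=\frac n2\log\frac vu+\frac{E|\varepsilon|^2-nv}{2v}-\Delta.$$

Define $f$ by $E[\rho_O|G]=\kappa G+f(G)$. We have
$$E[\rho_O|U,G]=E[\rho_O|G],\qquad E|Z-u\rho_O|^2=nv,\qquad 2E\langle\tau,G\rangle=E|U|^2-n-\Pi .$$
Expanding $E|\varepsilon|^2$ with these identities gives
$$h(H)-h(O)\le\frac n2\log\frac s{s+u}+\frac{E|U|^2-n}{2s}+\frac\Pi{2u}+\frac uvE\langle\tau,f(G)\rangle-\Delta.\tag{6}$$

**Step 2: bound $f$ using the slack $\Delta$.** Let $\xi\sim N(0,(1-1/u)I)$ be independent of everything above, and put $G_1=Z/u+\xi$. Then $G_1\sim N(0,I)$, and $Z-G_1\sim N(0,(u-1)I)$ is independent of $G_1$. The expression
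$$O=X+G+G_1+(Z-G_1)$$
is symmetric in $G$ and $G_1$. Hence $E[\rho_O|G_1]=\kappa G_1+f(G_1)$.

Put $\xi'=\xi+\tau/u$ and $Q=N(0,vI)\otimes N(0,(1-1/u)I)$. Given $(\varepsilon,O,\tau)$, the vector $\xi'$ has law $N(\tau/u,(1-1/u)I)$. The chain rule and convexity of relative entropy give
$$E\,D\big(\operatorname{law}(\varepsilon,\xi'\mid O)\,\big\|\,Q\big)\le\Delta+\frac\Pi{2u(u-1)}.\tag{7}$$

Make the invertible linear change of variables
$$\zeta=\varepsilon+\frac v{u-1}\xi',\qquad \omega=\xi'-\frac\varepsilon u .$$
Under $Q$ these two vectors are independent, and $\zeta\sim N(0,v'I)$ with $v'=v+\frac{v^2}{u(u-1)}$. Under the true law, $\omega=G_1-\rho_O$, so $(\omega,O)$ determines $G_1$. By the chain rule, (3) and Jensen's inequality, the left side of (7) is at least $E|E[\zeta|G_1]|^2/(2v')$.

Now $\tau$ is centered and independent of $G_1$. Also $E[Z|G_1]=G_1$ and $E[\xi|G_1]=(1-1/u)G_1$. Thus
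$$E[\zeta|G_1]=\Big(-1+u\kappa+\frac vu\Big)G_1+uf(G_1)=uf(G_1).$$
We conclude that
$$\frac{u^2E|f(G)|^2}{2v'}\le\Delta+\frac\Pi{2u(u-1)}.$$

**Step 3: the cross term.** Note that $v'/v^2=1/s+1/(u-1)$. By Cauchy–Schwarz and Step 2,
$$\frac uvE\langle\tau,f(G)\rangle\le\frac{u^2E|f(G)|^2}{2v'}+\frac{v'\Pi}{2v^2}\le\Delta+\frac\Pi2\Big(\frac1{u(u-1)}+\frac1s+\frac1{u-1}\Big).$$
Substitute this in (6). The terms $\Delta$ cancel, and the total coefficient of $\Pi/2$ is $1/s+2/(u-1)$. Finally use $\Pi/2\le D(U)$. ∎

## 6. Three entropy inequalities

The next proposition says that, above fixed thresholds, Gaussian noise is extremal among all noises with the same Fisher information.

**Proposition 4.** Let $W=A+Z$ be smoothed, with $Z\sim N(0,\sigma^2I)$ and $J(W)=1$. Let $X$ be independent of $(A,Z)$, with $E|X|^2\le np$.

**(a)** $I(X;X+W)\le\frac n2\log\max\{9,\,1+p\}$.

**(b)** If $X$ is smoothed, then $h(A+X)-h(W)\le\frac n2\log\max\{15,\,1+p-\sigma^2\}$.

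**(c)** Let $O$ be $X$ plus independent $N(0,bI)$ noise, with $b>0$, and define $q\ge0$ by $J(O)=1/(q+b)$. Then
$$I(X;X+W)-I(X;O)\le\frac n2\log\max\Big\{19,\ \frac{(1+q)b}{q+b}\Big\}.$$

*Proof.* Take $T,U,B,\bar D$ from Lemma 2, with $T$ conditionally independent of everything else given $W$. Since $J(W)=1$,
$$E|U|^2=n+B,\qquad h(U|T)=\tfrac n2\log(2\pi e)+\tfrac B2-\bar D\ \ge\ \tfrac n2\log(2\pi e)+\tfrac B{18}.\tag{8}$$
Since $X$ is independent of $(W,T)$,
$$I(X;X+W)\le I(X;X+W|T)=h(X+U|T)-h(U|T).\tag{9}$$

**(a)** For every $s\ge9$, inequalities (4), (8) and (9) give
$$I(X;X+W)\le\frac n2\log s+\frac{E|X|^2-n(s-1)}{2s},\tag{10}$$
because the remaining term $B/(2s)-B/18$ is nonpositive. Take $s=\max\{9,1+p\}$.

**(b)** Data processing gives $I(A+X;T)\le I(W;T)$. Therefore
$$h(A+X)-h(W)\le h(A+X|T)-h(W|T)\le h(U-Z+X)-h(U|T).$$
Since $E[Z|W,T]=\sigma^2\rho_W$, we have $E\langle U,Z\rangle=n\sigma^2-\sigma^2E\langle T,\rho_W\rangle$. By (2), $\sigma^2\le1$. The vector $U-Z$ is centered and independent of $X$, so (5) gives
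$$E|U-Z+X|^2\le n(1+p-\sigma^2)+\tfrac53B .$$
Take $s=\max\{15,1+p-\sigma^2\}$. By (4) and (8),
$$h(A+X)-h(W)\le\frac n2\log s+\frac{5B}{6s}-\frac B{18}\le\frac n2\log s.$$

**(c)** By (2), the estimation error per coordinate is
$$x:=\tfrac1nE|X-E[X|O]|^2=\frac{qb}{q+b}.$$

Suppose first that $x\le18$. The left side of (c) is at most $I(X;X+W|O)$. Given $O$, the vectors $X$ and $W$ remain independent, and the law of $W$ is unchanged. Apply (10) with $s=19$ to $X-E[X|O]$, conditionally on $O$, and average. The result is at most $\frac n2\log19$.

Suppose now that $x>18$. Then $q,b>18$. Apply Lemma 3 conditionally on $T$ and average. Combine the result with (9), the equalities in (8), and $I(X;O)=h(O)-\frac n2\log(2\pi eb)$. The left side of (c) is then at most
$$\frac n2\log\frac{(1+q)b}{q+b}+\frac B{2(1+q)}-\frac B2+\Big(1+\frac1{1+q}+\frac2{b-2}\Big)\bar D .$$
Since $\bar D\le\frac49B$, the terms after the logarithm total at most
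$$\frac B{18}\Big(\frac{17}{1+q}+\frac{16}{b-2}-1\Big)\le\frac B{18}\Big(\frac{18}q+\frac{18}b-1\Big)=\frac B{18}\Big(\frac{18}x-1\Big)\le0.\qquad∎$$

## 7. Proofs of the theorems

### Bounds for an arbitrary code

Put $W_i=\sqrt{a_i}X_i+Z_j$, so that $Y_i=X_i+W_j$. When $a_i>0$, define $q_i$ by
$$J(W_i)=\frac1{1+a_iq_i}=\frac1{N_i}.$$
By (2), $q_i\in[0,P_i]$ and
$$\tfrac1nE|X_i-E[X_i|W_i]|^2=q_i/N_i.\tag{11}$$
Set
$$y_i=\tfrac1nh(Y_i)-\tfrac12\log(2\pi e),\qquad w_i=\tfrac1nh(W_i)-\tfrac12\log(2\pi e).$$
Then $I(X_i;Y_i)=n(y_i-w_j)$ and $I(X_i;W_i)=nw_i\ge0$.

For $a_1,a_2>0$, every code satisfies
$$y_i\le\alpha_i,\tag{12}$$
$$y_i-w_j\le\max\{\tfrac12\log9,\ \beta_i\},\tag{13}$$
$$y_i-w_i\le\max\{\tfrac12\log(15/a_i),\ \gamma_i\},\tag{14}$$
$$y_i-w_1-w_2\le\max\{\tfrac12\log19,\ \delta_i\}.\tag{15}$$
Inequality (12) is maximum entropy. The others follow from Proposition 4 by scaling.

- For (13), use (a) with $X=X_i/\sqrt{N_j}$ and $W=W_j/\sqrt{N_j}$. This needs only $a_j>0$.
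- For (14), use (b) with $W=W_i/\sqrt{N_i}$, $A=\sqrt{a_i/N_i}\,X_i$ and $X=\sqrt{a_i/N_i}\,W_j$. Here $\sigma^2=1/N_i$ and $p=a_i(1+a_jP_j)/N_i$. Thus $A+X=\sqrt{a_i/N_i}\,Y_i$ and $1+p-\sigma^2=a_ie^{2\gamma_i}$.
- For (15), use (c) with $X=X_i/\sqrt{N_j}$, $W=W_j/\sqrt{N_j}$ and $O=W_i/\sqrt{a_iN_j}$. Here $b=1/(a_iN_j)$ and $q=q_i/N_j$.

Now take a sequence of codes achieving $(R_1,R_2)$. The numbers $y_i,w_i,q_i$ are bounded, so they converge along a subsequence. We use the same symbols for the limits. The limits satisfy (12)–(15), and Fano's inequality gives
$$R_i\le y_i-w_j .\tag{16}$$

### Proof of Theorem 1

Only the converse is needed. We show that the left sides of (13)–(15) exceed the constant entries of the maxima.

By (16), (12) and the assumed lower bound on the sum rate,
$$y_i-w_1-w_2\ge R_1+R_2-y_j>\tfrac12\log19 .$$
So (15) gives $y_i-w_1-w_2\le\delta_i$. Since $w_i\ge0$, we also have $y_i-w_j>\frac12\log9$, so (13) gives $y_i-w_j\le\beta_i$.

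The hypothesis $a_j(1+a_iP_i)\ge15$ implies that both $\frac12\log(15/a_j)$ and $\gamma_j$ are at most $\frac12\log(1+a_iP_i)$. By (14), $y_j-w_j\le\frac12\log(1+a_iP_i)$. Hence
$$y_i-w_i\ge R_1+R_2-(y_j-w_j)>\frac12\log\frac{19(1+P_i+a_jP_j)}{1+a_iP_i}\ge\frac12\log\frac{19}{a_i}.$$
The last step uses $a_i(1+a_jP_j)\ge1$. So (14) gives $y_i-w_i\le\gamma_i$.

Using (16) again,
$$\begin{aligned}
R_i&\le y_i-w_j\le\beta_i,\\
R_1+R_2&\le y_j+(y_i-w_1-w_2)\le\alpha_j+\delta_i,\\
R_1+R_2&\le(y_1-w_1)+(y_2-w_2)\le\gamma_1+\gamma_2,\\
2R_i+R_j&\le y_i+(y_i-w_1-w_2)+(y_j-w_j)\le\alpha_i+\delta_i+\gamma_j .
\end{aligned}$$
These are exactly the inequalities (1). ∎

### Proof of Theorem 2

Take $q_1=q_2=q$, drop the indices, and let $S=1+P+aP$. The two sum-rate bounds in (1) are $\frac12\log F(q)$ and $\frac12\log\Phi(q)$, where
$$F(q)=\frac{S\,(1+(1+a)q)}{(1+aq)^2},\qquad \Phi(q)=\frac{(1+q+aP)^2}{(1+aq)^2}.$$
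Put
$$q_A=a^2P+a-1,\qquad q_B=\frac{1-a}{a(1+a)},\qquad q^*=\min(q_A,q_B).$$
The function $\Phi$ decreases, because $a(1+aP)>1$. The function $F$ increases up to $q_B$ and then decreases. Moreover,
$$\Phi(q)-F(q)=\frac{(q_A-q)(P-q)}{(1+aq)^2}.$$
It follows that
$$\max_{0\le q\le P}\min\{F(q),\Phi(q)\}=F(q^*)\le\Phi(q^*).$$
The hypotheses give $39\le q^*\le P$, so
$$F(q^*)\ge F(39)\ge 40S/1.39^2>19S.$$

**Achievability.** Take $q=q^*$ and $R_1=R_2=R=\frac14\log F(q^*)$. Then $2R=\alpha+\delta$ and $R\le\gamma$. Also $\gamma\le\beta$, since $q+aP\le aq+P$. All the inequalities (1) follow.

**Converse.** Suppose a sum rate above $\frac12\log F(q^*)$ were achievable. Concatenate each code with the same code with the users exchanged, using independent messages. This preserves the sum rate. Fisher information adds over independent blocks, so the new codes have $q_1=q_2$.

The hypotheses of Theorem 1 hold, since $a(1+aP)\ge40$ and $F(q^*)>19S$. Its proof places the new rate pair in some $\mathcal H(q,q)$. The sum rate is then at most $\frac12\log F(q^*)$, a contradiction.

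Finally,
$$F(q_A)=\Big(\frac{aS}{1-a+a^2+a^3P}\Big)^2,\qquad F(q_B)=\frac{(1+a)^2S}{4a},$$
and $q_A\le q_B$ exactly when $a^3(1+a)P\le1-a^3$. ∎

### Proof of Theorem 3

When $a_2=0$, the polygon in the statement is $\mathcal H(q,P_2)$. Every other inequality in (1) repeats one of the three listed or is a sum of two of them. So $\mathcal Z$ is achievable.

For the converse, put $q=q_1$ and note that $w_2=0$. Let $Z'\sim N(0,I)$ be independent of everything else. The pair $(W_1,\sqrt{1-a}\,X_1+Z')$ has a sufficient statistic for $X_1$ equal to $X_1$ plus unit Gaussian noise. By maximum entropy and (11),
$$y_1-w_1=\tfrac1nI\big(X_1;\sqrt{1-a}\,X_1+Z'\,\big|\,W_1\big)\le\frac12\log\Big(1+\frac{(1-a)q}{1+aq}\Big)=\frac12\log\frac{1+q}{1+aq}.$$
Pass to the limit as before. The inequalities $R_1\le y_1\le\alpha_1$ and $R_1+R_2\le(y_1-w_1)+\alpha_2$ are two of the required bounds. Inequality (13) with $i=2$ gives
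$$R_2\le\frac12\log\max\Big\{9,\ 1+\frac{P_2}{1+aq}\Big\}.$$
The entry $9$ can be dropped if $P_2\ge8(1+aP_1)$, and also if $R_2>\log3$. This proves parts 1 and 2.

For part 3, let $P_2>8$ and take $R_2$ close to $\frac12\log(1+P_2)$, so that part 2 applies. The sum-rate bound increases with $q$, so the best choice satisfies $1/(1+aq)=(e^{2R_2}-1)/P_2$. The boundary near the corner is therefore
$$R_1=\frac12\log\Big[\frac{1+aP_1+P_2}{a}\Big(1-\frac{(1-a)(e^{2R_2}-1)}{P_2}\Big)\Big]-R_2 .$$
Differentiating at $e^{2R_2}=1+P_2$ gives the stated slope. ∎
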